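# Hyperscaling and cluster capacity for percolation on transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hyperscaling relation $\delta=(d+2-\eta)/(d-2+\eta)$ for critical Bernoulli bond percolation on $\mathbb Z^d$ in every dimension $2\le d\le 6$. The exponents $\delta$ and $\eta$, which govern the cluster volume and the two-point function, are defined here as integrability thresholds, so the theorem has no unproven hypothesis. For $d\ge3$ only one of the two inequalities was known. More generally, on every transitive graph with $p_c<1$, either $\delta$ takes its mean-field value $2$ or hyperscaling holds.

If $d\le6$ and $\eta$ exists in the usual pointwise sense, we deduce that $\delta$ and the fractal dimension exist too. In three dimensions we then also show that the one-arm exponent exists and satisfies $3\rho=\delta+1$, and that the expected number of spanning clusters is subpolynomial. The proofs rest on a new inequality for the capacity of a cluster with respect to the two-point function.

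## 1 Introduction

Let $G=(V,E)$ be a connected, locally finite graph. **Bernoulli bond percolation** with parameter $p$ declares each edge **open** with probability $p$, independently of the others. We write $K_v$ for the **cluster** of $v$, the set of vertices joined to $v$ by open paths, and $\tau(u,v)=\mathbb P(u\leftrightarrow v)$ for the **two-point function**. Our subject is the model at the **critical parameter** $p_c$, above which infinite clusters appear.

On $\mathbb Z^d$, let $|x|$ be the supremum norm, $B_r=\{|x|\le r\}$ and $\partial B_r=\{|x|=r\}$. One expects that there are **critical exponents** $\eta,\delta,\rho$ such that, at $p_c$,
$$\tau(0,x)=|x|^{-d+2-\eta+o(1)},\tag{1.1}$$
$$\mathbb P(|K_0|\ge n)=n^{-1/\delta+o(1)},\tag{1.2}$$
$$\mathbb P(0\leftrightarrow\partial B_r)=r^{-1/\rho+o(1)}.\tag{1.3}$$

In high dimensions the exponents take their mean-field values. In particular, $\delta=2$ under the **triangle condition** [AN, BA]. This condition holds on $\mathbb Z^d$ for $d\ge11$ [HS, FH]. Hutchcroft [H2] proved it for nonunimodular transitive graphs, and it was recently extended to all nonamenable quasi-transitive graphs [O1]. It is suggested in [H2] that volume growth of degree greater than six should suffice. In lower dimensions, the exponents are predicted to obey identities that involve the dimension explicitly; see [Gr, Chapter 9].

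**Conjecture 1.1 (Hyperscaling).** *If $2\le d\le6$ then*
$$\delta=\frac{d+2-\eta}{d-2+\eta}\qquad\text{and}\qquad d\rho=\delta+1 .$$

Kesten [Ke] proved these relations for $d=2$, assuming that the exponents exist, by arguments that depend on planarity. For $3\le d\le6$, earlier progress has been of two kinds.

First, there are hyperscaling *inequalities*, beginning with the work of Chayes and Chayes [CC] and Tasaki [Ta]. Hutchcroft [H3] showed that $\delta\ge(d+2-\eta)/(d-2+\eta)$, and Gladkov [Gl] found a related pointwise inequality. These results also hold in high dimensions, where they are strict.

Second, Borgs, Chayes, Kesten and Spencer [BCKS] derived the equalities from the hypothesis that certain critical crossing probabilities stay bounded away from one. This hypothesis limits the number of macroscopic clusters in a box, which is the basic distinction between low and high dimensions [Ai].

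Hyperscaling has also been proved for hierarchical and long-range models [H5, H6], using the special structure of those models. For nearest-neighbour percolation with $3\le d\le 6$, even the absence of an infinite critical cluster is recent [O2].

In this paper we prove the first relation of Conjecture 1.1 for all $d\le6$, and the second for $d=3$ provided that $\eta$ exists. The first can be formulated without assuming that any limit exists. For critical percolation on a transitive graph with root $o$, set
$$\delta^*=\inf\{t>0:\mathbb E|K_o|^{1/t}<\infty\},\qquad q^*=\inf\Big\{q\ge1:\sum_{x\in V}\tau(o,x)^q<\infty\Big\},$$
where $\inf\emptyset=\infty$. On $\mathbb Z^d$, define $\eta^*$ by $d-2+\eta^*=d/q^*$. If (1.1) holds then $\eta^*=\eta$, and if (1.2) holds then $\delta^*=\delta$.

**Theorem 1.2.** *For critical percolation on $\mathbb Z^d$ with $2\le d\le6$,*
$$\delta^*=2q^*-1=\frac{d+2-\eta^*}{d-2+\eta^*}.$$

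### 1.1 Pointwise exponents and three dimensions

The existence of $\eta$ alone forces other exponents to exist. Let $X_r=\max_v|K_v\cap B_r|$. We leave aside the degenerate value $\eta=2-d$, for which $\delta^*=\infty$.

**Theorem 1.3.** *Let $2\le d\le6$, and suppose that (1.1) holds with $\eta>2-d$. Then (1.2) holds with $\delta=(d+2-\eta)/(d-2+\eta)$, and $\log X_r/\log r\to(d+2-\eta)/2$ in probability.*

Let $N_r$ be the number of clusters that meet both $B_r$ and $\partial B_{2r}$.

**Theorem 1.4.** *Let $d=3$, and suppose that (1.1) holds with $\eta>-1$. Then (1.3) holds with $\rho=2/(1+\eta)$, so that $3\rho=\delta+1$. Moreover, $\mathbb EN_r\le r^{o(1)}$.*

The proof gives $d\rho=\delta+1$ and $\mathbb EN_r\le r^{o(1)}$ whenever $d\le6$ and (1.1) holds with $0<d-2+\eta\le2$. The last inequality is automatic for $d=3$. For $d=4$ it says that $\eta\le0$, as is predicted.

### 1.2 A dichotomy for transitive graphs

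Most of the proof of Theorem 1.2 uses no Euclidean geometry.

**Theorem 1.5.** *Let $G$ be an infinite, connected, locally finite, transitive graph with $p_c<1$. Then*
$$\delta^*=\max\{2,\,2q^*-1\}.$$
*Moreover, if $q\ge3/2$ and $\sum_x\tau(o,x)^q<\infty$ at $p_c$, then*
$$\mathbb P(|K_o|\ge n)\le C(\log n)^{5/2}\,n^{-1/(2q-1)}\qquad\text{for all }n\ge2.\tag{1.4}$$

Thus hyperscaling can fail only if the volume exponent is mean-field. One may view (1.4) as a sharp version of the Barsky–Aizenman theorem for a divergent triangle diagram. The quantitative form of that theorem in [H4] loses a factor of the square of the diagram. Our argument loses, up to logarithms, the square root of a truncated diagram, which is exactly the loss that hyperscaling predicts.

### 1.3 The capacity of a cluster

For a finitely supported function $f:V\to[0,\infty)$ and a finite nonempty set $S$, define
$$\|f\|_\tau^2=\sum_{u,v}f(u)\tau(u,v)f(v),\qquad \operatorname{Cap}(S)=\Big(\min_\mu\|\mu\|_\tau^2\Big)^{-1},$$
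where $\mu$ ranges over the probability measures on $S$. We call $\operatorname{Cap}(S)$ the **capacity** of $S$, and set $\operatorname{Cap}(\emptyset)=0$.

A **target** is a random set $Z\subseteq V$, independent of the percolation, for which the events $\{v\in Z\}$ are independent. Deterministic sets and ghost fields are examples.

All of the theorems above come from the following inequality. It says that if single vertices reach a target with probability $\theta$, then a cluster of capacity much larger than $\theta^{-2}$ is very unlikely to miss it.

**Theorem 1.6.** *For each $p\in(0,1)$ and $q\ge1$ there is a constant $C$ with the following property. Consider percolation with parameter $p$ on a graph, possibly with multiple edges, whose degrees are at most $\Delta$ and for which $\sum_w\tau(v,w)^q\le A$ for every $v$. Let $Z$ be a target, and suppose that $\mathbb P(w\leftrightarrow Z)\ge\theta>0$ for every $w$ in a set $W$. For a vertex $o$, an integer $n\ge1$ and a real $x\ge1$, let*
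$$\mathscr B=\{|K_o|\le n,\ \operatorname{Cap}(K_o\cap W)\ge x\}.$$
*Then the following hold whenever $L\ge C\log(2A\Delta n/\theta)$.*

1. $\displaystyle \mathbb P(\mathscr B)\le e^{-L}+C\Big(1+\frac{L^2}{\theta\sqrt x}\Big)\mathbb P(o\leftrightarrow Z)$.
2. *If $\theta\sqrt x\ge CL^2$, then $\mathbb P(\mathscr B,\ o\nleftrightarrow Z)\le e^{-L}$.*

**Corollary 1.7.** *In the setting of Theorem 1.5, suppose that $G$ is unimodular and $q^*<\infty$. Then, at $p_c$,*
$$\mathbb P(\operatorname{Cap}(K_o)\ge x)\le C(\log x)^2x^{-1/2}\qquad\text{for all }x\ge2.$$

These statements have two close relatives. With $x=1$, the first part of Theorem 1.6 is a weak form of the gluing inequality proposed by Kozma and Nitzan [KNi]. What matters for us is the additional factor $\sqrt x$.

Corollary 1.7 parallels a property of the Gaussian free field on cable graphs. Drewitz, Prévost and Rodriguez [DPR] computed the law of the Green-function capacity of a cluster in that model, found a tail of order $x^{-1/2}$, and used it to obtain critical exponents. The free field has an exploration martingale whose quadratic variation is explicit [DW]. We show that for Bernoulli percolation the corresponding quadratic variation can be bounded below by the capacity, up to logarithms. Fluctuation and entropy estimates along cluster explorations have many earlier uses, notably in [AKN] and [DM].

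### 1.4 Organisation and overview

- Section 2 collects the tools we need. The main one is Hutchcroft's universal tightness theorem.
- Section 3 proves Theorem 1.6.
- Section 4 shows that clusters of large volume have large capacity, and deduces Theorem 1.5 and Corollary 1.7.
- Section 5 shows that $q^*\ge3/2$ for $d\le6$, and deduces Theorems 1.2 and 1.3.
- Section 6 shows by a bootstrap that long clusters have large capacity, and deduces Theorem 1.4.
- Section 7 contains remarks and open problems.

## 2 Background, definitions, and basic tools

We use the Harris and BK inequalities freely; see [Gr]. A transitive graph is **unimodular** if it satisfies the **mass-transport principle** $\sum_vF(o,v)=\sum_vF(v,o)$ for every nonnegative automorphism-invariant $F$.

### 2.1 Known results

The first three facts concern critical percolation on an infinite transitive graph with $p_c<1$.

**(F1)** $\delta^*\ge2$ [AB, AV].

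**(F2)** If $G$ is nonunimodular, then $\mathbb P(|K_o|\ge n)\asymp n^{-1/2}$ [H2].

**(F3)** If $q^*<\infty$, then all clusters are finite almost surely. For nonamenable $G$ this follows from [H1]. For amenable $G$, an infinite cluster would be unique [GKN], and Harris's inequality would bound $\tau$ away from zero.

**(F4)** For critical percolation on $\mathbb Z^d$, there is $c>0$ such that each face $F$ of each box $B_k$, $k\ge1$, satisfies
$$\sum_{y\in F}\mathbb P(0\leftrightarrow y\text{ in }B_k)\ge c.$$
This follows by symmetry from the inequality $\varphi_{p_c}(B_k)\ge1$ of [DT].

### 2.2 The equilibrium measure

Capacity is increasing in the set, and $1\le\operatorname{Cap}(S)\le|S|$ for finite nonempty $S$. We call a minimiser $\mu$ in the definition of $\operatorname{Cap}(S)$ an **equilibrium measure**. Moving mass between two points of its support shows that the potential of $\mu$ is constant there. Hence
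$$\sum_v\tau(w,v)\mu(v)=\operatorname{Cap}(S)^{-1}\qquad\text{whenever }\mu(w)>0.\tag{2.1}$$

### 2.3 The cluster of greatest weight

Write $f(S)=\sum_{v\in S}f(v)$ and $X_f=\max_vf(K_v)$. The next lemma is a weighted form of the universal tightness theorem of [H3], with essentially the same proof.

**Lemma 2.1.** *Consider percolation on any graph, and let $f\ge0$ be nonzero and finitely supported. For every $m>\max f$ and every integer $k\ge1$,*
$$\mathbb P(X_f\ge2km)\le\mathbb P(X_f\ge m)^k.\tag{2.2}$$
*Consequently $\mathbb P(X_f\ge4k\|f\|_\tau)\le4^{-k}$. Moreover, every event $\mathscr C$ of probability $\beta$, possibly involving additional randomness, satisfies*
$$\mathbb E[X_f;\mathscr C]\le C\|f\|_\tau\,\beta\log(e/\beta),\tag{2.3}$$
*where $C$ is universal.*

*Proof.* If $X_f\ge2km$, there is a finite open tree of weight at least $2km$. Root it. Among the vertices whose descendant tree has weight at least $m$, choose one, $v$, farthest from the root. Starting from $\{v\}$, add the descendant trees of the children of $v$ one at a time, until the weight reaches $m$. The resulting subtree has weight in $[m,2m)$.

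Remove this subtree except for $v$, and repeat. We obtain $k$ edge-disjoint open trees of weight at least $m$, so (2.2) follows from the BK inequality.

Now $\|f\|_\tau^2$ is the expectation of $\sum_Kf(K)^2$, where the sum is over all clusters. Thus $\max f\le\|f\|_\tau$ and $\mathbb P(X_f\ge2\|f\|_\tau)\le1/4$. Taking $m=2\|f\|_\tau$ gives the second claim. Integrating $\min\{\beta,\mathbb P(X_f\ge t)\}$ over $t$ gives (2.3). ∎

***Notation.*** *Constants $c,C$ may change from line to line. In Section 3 they depend only on $p$ and $q$, and afterwards they may also depend on the graph. From Section 4 onwards, $p=p_c$. We write $B_r(y)=y+B_r$. A quantity is **negligible** if it decays faster than every power of $r$.*

## 3 The capacity inequality

This section proves Theorem 1.6, whose notation we keep throughout.

We explore $K_o$ one edge at a time. Let $\Phi_0=\{o\}$. At step $t\ge1$, choose by a fixed rule an unrevealed edge $e_t$ with one endpoint in $\Phi_{t-1}$ and the other endpoint, $v_t$, outside it. Reveal its state $\omega_t\in\{0,1\}$. Set $\Phi_t=\Phi_{t-1}\cup\{v_t\}$ if it is open, and $\Phi_t=\Phi_{t-1}$ otherwise.

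Stop at the first time $T$ at which $|\Phi_T|=n$ or no such edge remains. Then $T\le\Delta n$, and $\Phi_T=K_o$ on the event $\{|K_o|\le n\}$. Let $(\mathcal F_t)$ be the filtration of the exploration. *The target is never revealed.*

Let $D_t$ be the cluster of $v_t$ in the configuration in which $e_t$ is set to be closed. Define
$$\mathscr C_t=\{o\notin D_t,\ D_t\cap Z\ne\emptyset\},\qquad \beta_t=\mathbb P(\mathscr C_t\mid\mathcal F_{t-1}),\qquad \zeta_t(w)=\mathbb P(\mathscr C_t,\ w\in D_t\mid\mathcal F_{t-1}).$$
We also put $\beta_0=\mathbb P(o\leftrightarrow Z)$ and $\zeta_0(w)=\mathbb P(o\leftrightarrow Z,\ w\in K_o)$.

**Proposition 3.1.** *Outside an event of probability at most $e^{-L}/2$, the event $\mathscr B$ implies that*
$$\sum_{t=0}^T\beta_t^2\ge\frac{c\,\theta^2x}{L^3}.$$

*Proof of Theorem 1.6 given Proposition 3.1.* Consider the martingale $u_t=\mathbb P(o\nleftrightarrow Z\mid\mathcal F_t)$. Given $\mathcal F_{t-1}$, let $u_t^0$ and $u_t^1$ be its values when $e_t$ is closed and open respectively. We claim that
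$$u_t^0-u_t^1\ge\beta_tu_t^0.\tag{3.1}$$
Indeed, the left side is the conditional probability that $\mathscr C_t$ occurs and that $o\nleftrightarrow Z$ when $e_t$ is closed. Condition further on $D_t$ and $Z\cap D_t$. On $\mathscr C_t$, the cluster of $o$ is then grown from $\Phi_{t-1}$ in the unexplored graph with $D_t$ deleted. It therefore misses $Z$ with probability at least $u_t^0$, which gives (3.1).

We also need an elementary estimate. Suppose that $N$ takes the values $N^0\ge N^1\ge0$ with probabilities $1-p$ and $p$, and that $N^0-N^1\ge yN^0$ for some $y\in[0,1]$. Then
$$\mathbb EN-(\mathbb E\sqrt N)^2=p(1-p)\big(\sqrt{N^0}-\sqrt{N^1}\big)^2\ge\tfrac14p(1-p)y^2\,\mathbb EN.$$
With $c_p=p(1-p)/8$, it follows that
$$\mathbb E\sqrt N\le e^{-c_py^2}\sqrt{\mathbb EN}.\tag{3.2}$$

*Part 2.* By (3.1) and (3.2), the process $\sqrt{u_t}\exp(c_p\sum_{1\le i\le t}\beta_i^2)$ is a supermartingale. Since $u_T\le\sqrt{u_T}$, for every $z\geq 0$ we have
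$$\mathbb P\Big(o\nleftrightarrow Z,\ \sum_{t=1}^T\beta_t^2\ge z\Big)=\mathbb E\Big[u_T;\ \sum_{t=1}^T\beta_t^2\ge z\Big]\le e^{-c_pz}.$$
If $\theta\sqrt x\ge CL^2$, Proposition 3.1 lets us take $z=cC^2L-1$. This proves part 2 for large $C$.

*Part 1.* Let $a=\varepsilon\min\{1,\theta\sqrt x/L^2\}$, where $\varepsilon\le1/2$ is a small constant, and let $m_t=1-u_t$. We may assume that $m_0<a$, as the claim is otherwise trivial. By the maximal inequality,
$$\mathbb P\Big(\max_{t\le T}m_t\ge a\Big)\le\mathbb P(o\leftrightarrow Z)/a.\tag{3.3}$$

Stop the process when $m_t$ first reaches $a$. Since $m_t\le m_{t-1}/p$, the stopped martingale $N_t=1-pm_t/a$ takes values in $[0,1]$. Before stopping we have $u_t^0\ge u_{t-1}\ge1/2$. By (3.1), we may therefore apply (3.2) to $N_t$ with $y=p\beta_t/(2a)$.

If $m_t$ never reaches $a$, then $N_T\ge1-p$. The resulting supermartingale thus gives
$$\mathbb P\Big(\max_{t\le T}m_t<a,\ \sum_{t=1}^T\beta_t^2\ge z\Big)\le(1-p)^{-1/2}\exp\Big(-\frac{c_pp^2z}{4a^2}\Big).\tag{3.4}$$
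Because $\beta_0=m_0<a$, Proposition 3.1 lets us take $z=(cL\varepsilon^{-2}-1)a^2$. For small $\varepsilon$, the right side of (3.4) is then at most $e^{-L}/2$. Combining this with (3.3) proves part 1. ∎

We prove Proposition 3.1 by estimating the array $\zeta_t(w)^2$ in two ways. A vertex that joins $K_o$ loses all chance of reaching $Z$ through a different cluster. That chance is a martingale, so it must have fluctuated, and this bounds the sum over $t$ from below. On the other hand, one step of the exploration can affect many vertices only if they tend to lie in a common cluster. This bounds the sum over $w$ from above.

**Lemma 3.2.** *Outside an event of probability at most $A(2n/\theta)^qe^{-2L}$, every $w\in\Phi_T\cap W$ satisfies*
$$\sum_{t=0}^T\zeta_t(w)^2\ge\frac{\theta^2}{16L}.\tag{3.5}$$

*Proof.* For $w\in W$, consider the martingale
$$R_t(w)=\mathbb P(w\leftrightarrow Z)-\mathbb P(w\leftrightarrow Z,\ w\notin K_o\mid\mathcal F_t).$$
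Opening $e_t$ never creates the event $\{w\leftrightarrow Z,\ w\notin K_o\}$. It destroys this event exactly when $\mathscr C_t$ holds and $w\in D_t$. Therefore
$$R_t(w)=\zeta_0(w)+\sum_{i=1}^t(\omega_i-p)\zeta_i(w).\tag{3.6}$$
If $w\in\Phi_T$, then $R_T(w)=\mathbb P(w\leftrightarrow Z)\ge\theta$.

We next claim that
$$R_t(w)\le\sum_{v\in\Phi_t}\tau(v,w).\tag{3.7}$$
Given $\mathcal F_t$, resample the revealed edges to obtain an unconditioned configuration. Suppose that in this configuration the cluster of $w$ meets $Z$ and avoids $\Phi_t$. Every revealed edge touches $\Phi_t$, and those that were open have both endpoints there. So $w$ has the same cluster in the original configuration, and this cluster is not $K_o$. A union bound over $v\in\Phi_t$ now gives (3.7).

Let $S_w$ be the first time that $R_t(w)\ge\theta/2$. By (3.7) and Minkowski's inequality in $\ell^q$, at most $A(2n/\theta)^q$ vertices have $S_w\le T$.

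Suppose that $w\in\Phi_T\cap W$ and that (3.5) fails. Then $\zeta_t(w)\le\theta/4$ for all $t$, so $R_{S_w}(w)\le3\theta/4$. After time $S_w$, the martingale (3.6) must therefore gain at least $\theta/4$, while the squares of its predictable coefficients sum to at most $\theta^2/(16L)$.

By Hoeffding's lemma, $\exp\big(\lambda\sum_i(\omega_i-p)\zeta_i(w)-\lambda^2\sum_i\zeta_i(w)^2/8\big)$ is a supermartingale for every $\lambda$. Given $\mathcal F_{S_w}$, such a gain thus has probability at most
$$\exp\Big(-2\Big(\frac\theta4\Big)^2\,\frac{16L}{\theta^2}\Big)=e^{-2L}.$$
Summing over $w$ completes the proof. ∎

**Lemma 3.3.** *Almost surely, for every $0\le t\le T$ and every finite nonempty set $S$ with equilibrium measure $\mu$,*
$$\sum_w\mu(w)\zeta_t(w)^2\le\frac{C\beta_t^2\log^2(e/\beta_t)}{\operatorname{Cap}(S)}.$$

*Proof.* Fix $t\ge1$ and a possible history of the first $t-1$ steps. On $\mathscr C_t$, the set $D_t$ is connected by unrevealed open edges. It therefore lies in a single cluster of the unconditioned configuration obtained by resampling the revealed edges. By (2.3),
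$$\sum_wf(w)\zeta_t(w)\le b\|f\|_\tau,\qquad b=C\beta_t\log(e/\beta_t),\tag{3.8}$$
for *every* finitely supported $f\ge0$. For $t=0$, the same bound follows directly from (2.3).

Take $f=\mu\zeta_t$. Using $2\zeta_t(v)\zeta_t(w)\le\zeta_t(v)^2+\zeta_t(w)^2$ and (2.1), we find
$$\|f\|_\tau^2\le\sum_w\mu(w)\zeta_t(w)^2\sum_v\tau(w,v)\mu(v)=\operatorname{Cap}(S)^{-1}\sum_w\mu(w)\zeta_t(w)^2.$$
Substituting this into (3.8) proves the lemma. ∎

*Proof of Proposition 3.1.* By the assumption on $L$, the exceptional event of Lemma 3.2 has probability at most $e^{-L}/2$. Suppose that it does not occur and that $\mathscr B$ does.

Lemma 3.3 holds for all sets simultaneously, so we may apply it to the random set $S=K_o\cap W$. Averaging (3.5) against an equilibrium measure of $S$ gives
$$\frac{\theta^2x}{16L}\le C\sum_{t=0}^T\beta_t^2\log^2(e/\beta_t).$$
The terms with $\beta_t<e^{-2L}$ contribute at most $C(\Delta n+1)L^2e^{-4L}\le\theta^2/(32L)$ to the right side. The remaining terms have $\log(e/\beta_t)\le3L$. Since $x\geq1$, the proposition follows. ∎

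## 4 The volume exponent on transitive graphs

Here we prove Theorem 1.5 and Corollary 1.7. In the next two lemmas, $G$ is unimodular and transitive, $q\ge3/2$, and $A=\sum_x\tau(o,x)^q<\infty$.

**Lemma 4.1.** *For $n\ge2$ and $x>0$,*
$$\mathbb P(|K_o|\le n,\ \operatorname{Cap}(K_o)\ge x)\le C(\log n)^2x^{-1/2}.$$

*Proof.* We may assume that $1\le x\le n$. Let $Z$ contain each vertex independently with probability $h$. Then $\mathbb P(w\leftrightarrow Z)=1-\mathbb E(1-h)^{|K_o|}$ for every $w$. By (F3), this increases continuously from $0$ to $1$ with $h$, so we can choose $h$ to make it equal to $1/n$. Apply part 1 of Theorem 1.6 with $W=V$, $\theta=1/n$ and $L=C\log n$. ∎

**Lemma 4.2.** *For $n\ge2$,*
$$\mathbb P\Big(n\le|K_o|\le2n,\ \operatorname{Cap}(K_o)<\frac{c\,n^{2/(2q-1)}}{\log n}\Big)\le\frac2n.$$

*Proof.* Let $\lambda=n^{-2/(2q-1)}$, so that $\lambda^{3/2-q}=\lambda n$. Put $g=\tau\mathbf 1(\tau\ge\lambda)$ and $f_v=g(v,\cdot)$. Then
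$$\sum_wg(v,w)\le A\lambda^{1-q},\qquad\sum_wg(v,w)^{3/2}\le A\lambda^{3/2-q}.$$
Using $\tau\le\lambda+g$ and the inequality $3abc\le(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}$, we obtain
$$\|f_v\|_\tau^2\le\lambda(A\lambda^{1-q})^2+\sum_{y,z}g(v,y)g(y,z)g(z,v)\le2(A\lambda n)^2.$$

Call $v$ **crowded** if $f_v(K_v)\ge4\lceil\log_2n\rceil\|f_v\|_\tau$. By Lemma 2.1, this has probability at most $n^{-2}$. The mass-transport principle gives
$$\mathbb P(|K_o|\le2n,\ K_o\text{ has a crowded vertex})\le\mathbb E\big[|K_o|;\ |K_o|\le2n,\ o\text{ is crowded}\big]\le2/n.$$

Suppose that $n\le|K_o|\le2n$ and that $K_o$ has no crowded vertex. Then every $v\in K_o$ satisfies
$$\sum_{w\in K_o}\tau(v,w)\le2\lambda n+f_v(K_v)\le C\lambda n\log n.$$
Hence the uniform measure $\mu$ on $K_o$ has $\|\mu\|_\tau^2\le C\lambda\log n$. ∎

*Proof of Theorem 1.5.* If $G$ is nonunimodular, (1.4) follows from (F2). Otherwise, Lemmas 4.1 and 4.2 give
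$$\mathbb P(n\le|K_o|\le2n)\le C(\log n)^{5/2}n^{-1/(2q-1)}.$$
Summing over dyadic scales and using (F3) yields (1.4). Thus $\delta^*\le\max\{2,2q^*-1\}$.

By (F1), it remains to show that $\delta^*\ge2q^*-1$. This is the inequality of [H3], whose short proof we recall. Suppose that $\mathbb P(|K_o|\ge n)\le Cn^{-s}$ for some $0<s<1$. Let $\Lambda$ be a finite set with $|\Lambda|\geq2$, and let $X=\max_v|K_v\cap\Lambda|$. Then
$$\mathbb P(X\ge m)\le m^{-1}|\Lambda|\,\mathbb P(|K_o|\ge m)\le\tfrac12\qquad\text{for }m=C|\Lambda|^{1/(1+s)}.$$
By (2.2), we have $X\le Cm\log|\Lambda|$ outside an event of probability $1/|\Lambda|$. Therefore
$$\sum_{x\in\Lambda}\tau(o,x)\le1+\mathbb E\min\{|K_o|,\,Cm\log|\Lambda|\}\le|\Lambda|^{(1-s)/(1+s)+o(1)}.$$
Applying this to finite subsets of $\{x:\tau(o,x)\ge\lambda\}$ shows that this set has at most $\lambda^{-(1+s)/(2s)-o(1)}$ elements. So $2q^*-1\le1/s$, and we let $s\uparrow1/\delta^*$. ∎

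*Proof of Corollary 1.7.* Choose $q>\max\{q^*,3/2\}$. Combine Lemma 4.1 with (1.4), taking $n=\lceil x^q\rceil$. ∎

## 5 Hyperscaling in dimension at most six

From now on $G=\mathbb Z^d$ with $d\ge2$, and we write $\tau(x)=\tau(0,x)$. The next proposition determines which side of the dichotomy applies when $d\le6$.

**Proposition 5.1.** *If $q^*<3/2$, then $\sum_{x\in B_r}\tau(x)\ge r^{2-o(1)}$.*

### 5.1 Deduction of the main theorems

*Proof of Theorem 1.2 given Proposition 5.1.* Suppose that $q^*<q<3/2$. By Hölder's inequality, $\sum_{x\in B_r}\tau(x)\le Cr^{d(1-1/q)}$. Since $d(1-1/q)<d/3\le2$, this contradicts Proposition 5.1. So $q^*\ge3/2$, and Theorem 1.5 gives $\delta^*=2q^*-1$. ∎

*Proof of Theorem 1.3.* Put
$$\sigma=d-2+\eta,\qquad D=d-\frac\sigma2,\qquad s=\frac{\sigma}{2D}.$$
By (F4) we have $\sigma\le d-1$. Also $q^*=d/\sigma\ge3/2$, so (1.4) gives
$$\mathbb P(|K_0|\ge n)\le n^{-s+o(1)}.\tag{5.1}$$

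By (1.1), $\|\mathbf 1_{B_r}\|_\tau^2=r^{2D+o(1)}$. Lemma 2.1 then shows that $\mathbb P(X_r\ge r^{D+\varepsilon})\to0$ for each $\varepsilon>0$.

For the lower bound, let $\varepsilon>0$ be small and let $m=r^{D-\varepsilon}$. Suppose that $\mathbb P(X_r\ge m)\le1-\varepsilon$ along a sequence of radii. By (2.2), $\mathbb P(X_r\ge m\log^2r)$ is negligible along that sequence. Then (5.1) gives
$$\|\mathbf 1_{B_r}\|_\tau^2=\sum_{y\in B_r}\mathbb E|K_y\cap B_r|\le r^{d+(1-s)(D-\varepsilon)+o(1)}=r^{2D-(1-s)\varepsilon+o(1)},$$
a contradiction. Hence $\log X_r/\log r\to D$ in probability.

Finally, count the vertices $y\in B_r$ with $|K_y\cap B_r|\ge n$. This gives
$$\mathbb P(|K_0\cap B_{2r}|\ge n)\ge\frac{n\,\mathbb P(X_r\ge n)}{|B_r|}.$$
Take $r=\lceil n^{1/(D-\varepsilon')}\rceil$ and let $\varepsilon'\downarrow0$. Since $d/D-1=s$, we obtain, for every $\varepsilon>0$,
$$\mathbb P\big(|K_0\cap B_{n^{1/D+\varepsilon}}|\ge n\big)\ge n^{-s-o(1)}.\tag{5.2}$$
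Together with (5.1), this proves (1.2) with $\delta=1/s$. ∎

### 5.2 Two arms in a half-space

The idea behind Proposition 5.1 is as follows. Paths from the origin that stay in a half-space and end within distance $r$ have total weight at least $cr$. When $q^*<3/2$, two such paths started close together usually lie in different clusters. Joining them just outside the half-space produces connections of total weight $r^{2-o(1)}$. There is little overcounting, because the joint can be located at the top of the resulting path.

*Proof of Proposition 5.1.* Fix $q\in(q^*,3/2)$, and let $r$ be large.

**Step 1: half-space arms.** Let $\mathbb H=\{y:y_1\le0\}$ and $H=\mathbb H\cap B_{2r}$, and put $\tau_H(a)=\mathbb P(0\leftrightarrow a\text{ in }H)$.

If $y$ lies on the face $\{y_1=k\}$ of $B_k$ and $k\le r$, then $B_k(-y)\subseteq H$. Translating by $-y$ gives $\tau_H(-y)\ge\mathbb P(0\leftrightarrow y\text{ in }B_k)$. Summing (F4) over $k\le r$, we find that
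$$\Sigma:=\sum_{a\in\mathcal A}\tau_H(a)\ge cr,\qquad\text{where }\mathcal A=\{a\in B_r:\tau_H(a)\ge r^{-d}\}.$$

Fix an enumeration of the self-avoiding paths in $H$. On the event $\{0\leftrightarrow a\text{ in }H\}$, let $\gamma_a$ be the first open path from $0$ to $a$, and otherwise let $\gamma_a=\emptyset$. Define
$$g(v)=\Sigma^{-1}\sum_{a\in\mathcal A}\mathbb P(v\in\gamma_a).$$
We claim that every $f\ge0$ satisfies
$$\sum_vg(v)f(v)\le C\log r\,\|\tau*f\|_\infty.\tag{5.3}$$

Normalise so that $\|\tau*f\|_\infty=1$. Let $Y$ be the supremum of $f(\gamma)$ over the open self-avoiding paths $\gamma$ starting at $0$. Ordering $k$ points along a path and applying the BK inequality gives $\mathbb EY^k\le k!$. Hence $\mathbb Ee^{Y/2}\le2$. By Jensen's inequality, the conditional mean of $Y$ given any event of probability at least $r^{-d}$ is at most $2\log(2r^d)$. This proves (5.3).

**Step 2: avoidance.** For $u\in\mathbb Z^d$ and $a,b\in\mathcal A$, let $\mathscr E_u(a,b)$ be the event that $0\leftrightarrow a$ in $H$, that $u\leftrightarrow b+u$ in $H+u$, and that $0\nleftrightarrow u$ in $\mathbb Z^d$.

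Given $K_0$, the probability that $u\leftrightarrow b+u$ in $(H+u)\setminus K_0$ is at least
$$\tau_H(b)-\sum_w\mathbf 1(w+u\in K_0)\,\mathbb P(w\in\gamma_b).$$
Given $\gamma_a=\gamma$, the edges outside $\gamma$ are conditioned on a decreasing event. Harris's inequality therefore gives
$$\mathbb P(0\leftrightarrow a\text{ in }H,\ z\in K_0)\le\sum_v\mathbb P(v\in\gamma_a)\tau(v,z).$$
Combining the two bounds,
$$\sum_{a,b\in\mathcal A}\mathbb P(\mathscr E_u(a,b))\ge\Sigma^2(1-I(u)),\qquad I(u)=\sum_{v,w}g(v)\tau(v-w-u)g(w).\tag{5.4}$$

By Young's inequality, $\tau*\tau*\tau\in\ell^t$, where $1/t=3/q-2>0$. Let $R=\lceil(\log r)^{3t}\rceil$, and let $\nu$ be the uniform measure on $\{2ke_2:1\le k\le R\}$. Applying (5.3) twice and then Hölder's inequality,
$$\sum_u\nu(u)I(u)\le C\log^2r\,\|\nu*\tau*\tau*\tau\|_\infty\le CR^{-1/t}\log^2r\le\tfrac12.$$
Fix $u=2ke_2$ with $k\le R$ and $I(u)\le1/2$.

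**Step 3: joining the arms.** We use a standard reflection argument, as in [Ce]. By (F4), each face of a box of radius $k$ contains a point that is connected to the centre, within the box, with probability at least $ck^{1-d}$. Choose $z$ so that $e_1$ is such a point for the face of $B_k(z)$ with the smallest first coordinate. Put
$$Q=B_k(z)\cup B_k(z+u)\subseteq\{y:y_1\ge1\}.$$
These two boxes are mirror images in their common face.

Let $\mathscr J$ be the event that the edges $\{0,e_1\}$ and $\{u,u+e_1\}$ are open and that $e_1\leftrightarrow u+e_1$ in $Q$. Connect $e_1$ in turn to $z$, to a suitable point of the common face, to $z+u$, and to $u+e_1$. Harris's inequality gives $\mathbb P(\mathscr J)\ge cR^{-4d}$.

For $v,y,y'\in\mathbb Z^d$, let $\mathscr F_v(y,y')$ be the event that $y\leftrightarrow y'$ in $(\mathbb H\cup Q)+v$ and that every open path from $y$ to $y'$ visits $Q+v$.

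The event $\mathscr E_u(a,b)$ remains true when all edges touching $Q$ are closed, and $\mathscr J$ depends only on those edges. Moreover, if $\mathscr J$ holds and $\mathscr E_u(a,b)$ holds once those edges are closed, then $\mathscr F_0(a,b+u)$ holds. By independence and (5.4),
$$\sum_{a,b\in\mathcal A}\mathbb P(\mathscr F_0(a,b+u))\ge cR^{-4d}\Sigma^2\ge cR^{-4d}r^2.\tag{5.5}$$

**Step 4: locating the joint.** Suppose that $\mathscr F_v(0,y)$ and $\mathscr F_{v'}(0,y)$ both hold, where $v_1\le v_1'$. There is an open path from $0$ to $y$ in $(\mathbb H\cup Q)+v$, and it must visit $Q+v'$. This set is disjoint from $\mathbb H+v$, so it meets $Q+v$. Hence $|v-v'|\le4R$.

It follows that $\sum_v\mathbb P(\mathscr F_v(0,y))\le(8R+1)^d\tau(y)$. Translating each term of (5.5) by $-a$, we conclude that
$$\sum_{y\in B_{3r}}\tau(y)\ge cR^{-5d}r^2=r^{2-o(1)}.\qquad∎$$

## 6 The one-arm exponent and spanning clusters

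This section proves Theorem 1.4. We assume that $d\le6$ and that (1.1) holds with
$$0<\sigma=d-2+\eta\le2.$$
For $d=3$, the upper bound follows from (F4). Write $\pi(r)=\mathbb P(0\leftrightarrow\partial B_r)$, rounding radii down where necessary.

Call $\kappa\in(0,\sigma]$ **admissible** if, for every $\varepsilon>0$, the probability
$$\mathbb P\big(0\leftrightarrow\partial B_r,\ \operatorname{Cap}(K_0\cap B_r)\le r^{\kappa-\varepsilon}\big)$$
is negligible. By Corollary 1.7, every admissible $\kappa$ satisfies
$$\pi(r)\le r^{-\kappa/2+o(1)}.\tag{6.1}$$

**Proposition 6.1.** *The exponent $\sigma$ is admissible.*

*Proof of Theorem 1.4 given Proposition 6.1.* We have $\tau((2r+1)e_1)\le\pi(r)^2$. Together with (6.1), this gives $\pi(r)=r^{-\sigma/2+o(1)}$. Thus $\rho=2/\sigma$, and $d\rho=\delta+1$ by Theorem 1.3.

To bound $N_r$, fix a small $\varepsilon>0$ and recall that $D=d-\sigma/2$. Let $Z$ contain each vertex of $B_{3r}$ independently with probability $h=r^{-D(1-\varepsilon)}$. By (5.2),
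$$\theta:=\min_{w\in B_{2r}}\mathbb P(w\leftrightarrow Z)\ge r^{-(1-\varepsilon)\sigma/2-o(1)}.$$

Call a cluster **spanning** if it is counted by $N_r$. Put $x=r^{(1-\varepsilon/2)\sigma}$ and $n=\lceil e^{\log^2r}\rceil$. By Proposition 6.1 and (5.1), outside an event of negligible probability, every spanning cluster $K$ satisfies $\operatorname{Cap}(K\cap B_{2r})\ge x$ and $|K|\le n$.

Since $\theta\sqrt x\ge r^{\varepsilon\sigma/4-o(1)}$, we may apply part 2 of Theorem 1.6 with $L=\log^3r$ at each root in $B_r$. Outside a further event of negligible probability, every spanning cluster therefore contains a vertex of $Z$. Such a vertex is connected to distance $r/2$, and so
$$\mathbb EN_r\le o(1)+h|B_{3r}|\,\pi(r/2)=r^{\varepsilon D+o(1)}.$$
As $\varepsilon$ was arbitrary, the proof is complete. ∎

We prove Proposition 6.1 by improving any admissible exponent smaller than $\sigma$. As in the work of Kozma and Nachmias [KNa], we use the fact that a cluster with a small trace on a sphere is likely to die soon afterwards. We first bound the probability that a whole box is connected to a large distance.

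**Lemma 6.2.** *If $\kappa\ge1$ is admissible, then uniformly in $1\le\ell\le r/4$,*
$$\mathbb P(B_\ell\leftrightarrow\partial B_r)\le r^{-\kappa/2+o(1)}\,\ell^{\sigma-\kappa/2}.$$

*Proof.* Fix a small $\varepsilon>0$. It suffices to prove the bound with an extra factor $r^{C\varepsilon}$. For $\ell\le r^\varepsilon$, this follows from (6.1) and a union bound. So assume that $\ell>r^\varepsilon$.

Consider the finite graph obtained from $B_r$ by identifying $\partial B_r$ to a single vertex $o$. Denote its two-point function and capacity by $\tau'$ and $\operatorname{Cap}'$. By the BK inequality,
$$\tau(u,v)\le\tau'(u,v)\le\tau(u,v)+\pi(r/2)^2\qquad\text{for }u,v\in B_{2\ell}.\tag{6.2}$$

If $y\in B_\ell$ is connected to $\partial B_r$, then it is connected to $\partial B_\ell(y)$. By admissibility and a union bound, outside an event of negligible probability, $B_\ell\leftrightarrow\partial B_r$ implies that $\operatorname{Cap}(K_o\cap B_{2\ell})\ge\ell^{\kappa-\varepsilon}$. By (6.1), we have $\pi(r/2)^2\le\ell^{-\kappa+\varepsilon}$ for large $r$. So (6.2) then gives $\operatorname{Cap}'(K_o\cap B_{2\ell})\ge\ell^{\kappa-\varepsilon}/2$.

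Apply part 1 of Theorem 1.6 in this finite graph, with $q=1$, $A=n=|B_r|$, $L=\log^2r$, and
$$Z=\{0\},\qquad W=B_{2\ell},\qquad x=\ell^{\kappa-\varepsilon}/2.$$
By (1.1) and (6.2), we may take $\theta=\ell^{-\sigma}r^{-o(1)}$. Since $\mathbb P(o\leftrightarrow Z)=\pi(r)$, the lemma follows from (6.1). ∎

*Proof of Proposition 6.1.* By (1.1) and a dyadic decomposition, every probability measure $\mu$ on $B_r$ satisfies
$$\|\mu\|_\tau^2\le r^{o(1)}\max_{y}\max_{1\le\ell\le2r}\ell^{-\sigma}\mu(B_\ell(y)).\tag{6.3}$$

If $0\leftrightarrow\partial B_r$, choose one vertex of $K_0$ on each of $\partial B_1,\dots,\partial B_r$. The uniform measure on these vertices has $\mu(B_\ell(y))\le3\ell/r$. Hence $\min\{1,\sigma\}$ is admissible, and we may assume that $\sigma>1$.

The supremum $\kappa$ of the admissible exponents is itself admissible. Suppose for a contradiction that $1\le\kappa<\sigma$. Fix a small $\varepsilon>0$, and let $R=\lceil r^{1-\varepsilon}\rceil$.

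Let $K^j$ be the cluster of $0$ inside $B_j$, and let $S_j=K^j\cap\partial B_j$. Let $\mathcal G_j$ be the $\sigma$-algebra generated by exploring $K^j$, that is, by revealing the edges of $B_j$ that touch it. Call $j$ **strong** if, in an independent configuration, the event
$$\{y\leftrightarrow\partial B_R(y)\text{ for some }y\in S_j\}\tag{6.4}$$
has probability at least $1/2$ given $S_j$. Otherwise call $j$ **weak**.

An open path from $0$ to $\partial B_{j+R}$ makes its last visit to $K^j$ at a vertex of $S_j$, and uses only unrevealed edges thereafter. So, when $j$ is weak,
$$\mathbb P(0\leftrightarrow\partial B_{j+R}\mid\mathcal G_j)\le\tfrac12.$$
The event on the left is $\mathcal G_{j+R}$-measurable. For each residue class modulo $R$, the probability that $0\leftrightarrow\partial B_r$ and that the class contains at least $k$ weak indices $j\le r-R$ is therefore at most $2^{-k}$. Take $k=\lceil r/(2R)\rceil$. Outside an event of negligible probability, $0\leftrightarrow\partial B_r$ then implies that at least $r/3$ indices $j\le r$ are strong.

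For each strong $j$, condition the independent configuration on (6.4), and let $\mu_j$ be the law of the first successful $y\in S_j$ in a fixed ordering. For $\ell\le R/5$, Lemma 6.2 gives
$$\mu_j(B_\ell(y))\le2\,\mathbb P(B_\ell\leftrightarrow\partial B_{R-\ell})\le r^{\varepsilon-\kappa/2+o(1)}\ell^{\sigma-\kappa/2}.$$
For $\ell>R/5$, the resulting bound on $\mu_j(B_\ell(y))$ is trivial.

Let $\mu$ be the average of the measures $\mu_j$ over the strong indices $j\le r$. It is supported on $K_0\cap B_r$. A box of radius $\ell$ meets at most $3\ell$ of the spheres, so
$$\mu(B_\ell(y))\le r^{\varepsilon+o(1)}\,\frac\ell r\,\min\Big\{1,\Big(\frac\ell{\ell_0}\Big)^{\sigma-\kappa/2}\Big\},\qquad\text{where }\ell_0=r^{\kappa/(2\sigma-\kappa)}.$$
After multiplication by $\ell^{-\sigma}$, this bound increases for $\ell\le\ell_0$, because $\kappa\le2$. It decreases for $\ell\ge\ell_0$, because $\sigma\ge1$. By (6.3),
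$$\operatorname{Cap}(K_0\cap B_r)\ge r^{1-\varepsilon-o(1)}\ell_0^{\sigma-1}.$$

Since $\varepsilon$ was arbitrary, the exponent $\kappa'=1+(\sigma-1)\kappa/(2\sigma-\kappa)\le\sigma$ is admissible. However,
$$\kappa'-\kappa=\frac{(\sigma-\kappa)(2-\kappa)}{2\sigma-\kappa}>0,$$
which contradicts the choice of $\kappa$. ∎

## 7 Remarks, examples, and open problems

### 7.1 Examples

The planar values $\eta=5/24$, $\delta=91/5$ and $\rho=48/5$, which are known for site percolation on the triangular lattice [LSW, SW], satisfy both relations. For $d=2$, our arguments derive Kesten's critical relations from (1.1) without using planar topology.

The exponent $1/2$ in Corollary 1.7 is optimal. Under the assumptions of Theorem 1.3, combining Lemma 4.2 with (5.2) gives a matching lower bound, so that
$$\mathbb P(\operatorname{Cap}(K_0)\ge x)=x^{-1/2+o(1)}.$$
Measured by capacity, critical clusters thus have the mean-field tail exponent even below six dimensions.

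### 7.2 Further questions

We have not proved that the limit in (1.1) exists, nor that $q^*<\infty$ when $3\le d\le6$. Theorem 1.5 does show that $q^*<\infty$ is equivalent to a power-law upper bound on the volume tail. It does not decide which side of the dichotomy applies when $7\le d\le10$.

**Question 7.1.** Assuming (1.1), does $d\rho=\delta+1$ hold for all $d\le6$? The recursion in Section 6 has a second fixed point at $\kappa=2$, and this is what restricts our proof to $d-2+\eta\le2$.

**Question 7.2.** Can the logarithm be removed from Corollary 1.7? Is $\mathbb EN_r$ bounded when $d=3$?

**Question 7.3.** Theorem 1.6 holds for every $p$. Can it be used to prove the near-critical scaling relations for $3\le d\le6$?

## Glossary of notation

| Symbol | Meaning | Section |
|---|---|---|
| $\delta^*,q^*,\eta^*$ | Exponents defined by integrability | 1 |
| $X_r$, $N_r$ | Largest cluster intersection with $B_r$; number of spanning clusters | 1.1 |
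| $\lVert f\rVert_\tau$, $\operatorname{Cap}$ | Energy norm and capacity for the kernel $\tau$ | 1.3 |
| $X_f$ | Greatest $f$-weight of a cluster | 2.3 |
| $\Phi_t$, $\beta_t$, $\zeta_t$ | Explored set and the associated martingale coefficients | 3 |
| $\sigma$, $D$ | $d-2+\eta$ and $d-\sigma/2$ | 5.1 |
| $\pi(r)$ | One-arm probability | 6 |
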